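\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ddb}{i\partial\bar\partial}
\def\eproof{$\Box$ \medskip}

\begin{document}

\title{\bf\Large Renormalized volume, Weil-Petersson Brownian motion, and the volume and torsion of random 3-manifolds}
\author{Claude}
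\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian path for the Weil-Petersson metric on the Teichm\"uller space of a genus $g$ surface determines random quasifuchsian manifolds, mapping tori and Heegaard splittings. We use renormalized volume to show that their hyperbolic volumes grow at the rate $3g-3$, and we compute the growth rate of the order of the first homology of the Heegaard splittings. The limit of $\log|H_1|/\vol$ is an explicit expression in the Weil-Petersson volumes of moduli spaces. It equals $38/(43\pi)$ in genus two and tends to the Bergeron-Venkatesh constant $1/(6\pi)$ as $g\to\infty$. For Brownian motion on a compact holomorphic family of curves with full monodromy, the limit is exactly $1/(6\pi)$.
\end{abstract}

\section{Introduction}

The link between the Weil-Petersson metric and the volumes of hyperbolic 3-manifolds is usually expressed by inequalities. Brock \cite{Br} showed that the convex core volume $V_C(X,Y)$ of the quasifuchsian manifold $Q(X,Y)$ is comparable to the distance from $X$ to $Y$. The renormalized volume $V_R(X,Y)$ gives an explicit upper bound \cite{Sch,KMc,BB}, and Bridgeman, Brock and Bromberg \cite{BBB} obtained lower bounds on volume by following its gradient flow.

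In this paper we follow the Weil-Petersson {\em heat flow} instead, and obtain equalities. Let $S$ be a closed oriented surface of genus $g\ge2$. By {\em Brownian motion} on a Riemannian manifold we mean the diffusion generated by the Laplacian $\Delta$. Our starting point is the following:

\begin{theorem}\label{martingale}
Weil-Petersson Brownian motion $X_t$ on $\Teich(S)$ is defined for all time, and $V_R(X_t,X_0)-(3g-3)t$ is a martingale. In particular
$$\E\,V_R(X_t,X_0)=(3g-3)\,t$$
for every $t\ge0$. Almost surely $V_C(X_t,X_0)/t\to3g-3$.
\end{theorem}

Our main concern is with closed manifolds. Choose $X_0$ uniformly in a fundamental domain $\cF$ for the mapping class group $\Mod(S)$, and let $f_t$ be the mapping class with $X_t\in f_t\cF$. Fix two handlebodies with boundary $S$. Let $M(f)$ be the manifold obtained by gluing them with $f$, and let $T(f)$ be the mapping torus. Let $V_{g,k}$ be the Weil-Petersson volume of the moduli space $\cM_{g,k}$, in the orbifold normalization with $V_{1,1}=\pi^2/12$, and put
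$$e_g=\frac{\pi^2}{3g-3}\cdot\frac{V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}}{V_{g,0}}.$$

\begin{theorem}\label{main}
With probability tending to one as $t\to\infty$, both $M(f_t)$ and $T(f_t)$ are hyperbolic and $M(f_t)$ is a rational homology sphere. The following limits hold in probability:
\begin{enumerate}
\item $\vol(M(f_t))/t$ and $\vol(T(f_t))/t$ converge to $3g-3$, and
\item $\log|H_1(M(f_t);\Z)|/t$ converges to $(3g-3)(1+e_g)/(6\pi)$.
\end{enumerate}
\end{theorem}

Bergeron and Venkatesh \cite{BV} conjectured that the logarithm of the torsion in first homology is asymptotic to $\vol/(6\pi)$ in congruence towers of arithmetic hyperbolic 3-manifolds. The constant is the $L^2$-torsion of hyperbolic space. Our manifolds are not constructed as covers of a fixed manifold, but the same constant governs them:

\begin{cor}\label{ratio}
As $t\to\infty$ we have, in probability,
$$\frac{\log|H_1(M(f_t);\Z)|}{\vol(M(f_t))}\longrightarrow\frac{1+e_g}{6\pi}
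=\frac1{6\pi}\left(1+\frac{\pi^2}{3g}+O(g^{-2})\right).$$
In genus two the limit is $38/(43\pi)$.
\end{cor}

Here the constant comes from Mumford's relation $12\lambda=\kappa+\delta$ on the moduli space of stable curves. Volume grows at a rate given by the class $\kappa=\kappa_1$, torsion grows at a rate given by the Hodge class $\lambda$, and $e_g$ is the contribution of the boundary divisor $\delta$. We can therefore remove the correction by avoiding the boundary. Suppose a closed K\"ahler manifold $B$ is the base of a holomorphic family of curves of genus $g$. Brownian motion on $B$ determines mapping classes $f_t$ through the monodromy (see Section 2.4).

\begin{theorem}\label{compact}
Suppose that $B$ is connected and the monodromy $\pi_1(B)\to\Mod(S)$ is onto. Then $M(f_t)$ is a hyperbolic rational homology sphere with probability tending to one, and
$$\frac{\log|H_1(M(f_t);\Z)|}{\vol(M(f_t))}\longrightarrow\frac1{6\pi}$$
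in probability. Such families exist for every $g\ge4$.
\end{theorem}

Random Heegaard splittings were introduced by Dunfield and Thurston \cite{DT}, who chose the gluing map by a random walk on $\Mod(S)$. In their model Maher \cite{Mah} proved hyperbolicity, Viaggi \cite{Via} proved a law of large numbers for the volume, and Baik et al.\ \cite{Baik} proved that the torsion grows exponentially. These results do not evaluate the growth rates. Rivin \cite{Riv} estimated the rates numerically for mapping tori and observed that the ratio of volume to logarithmic torsion did not approach $6\pi$ for the walks he tested. Large injectivity radius at most points does not force that ratio either, by examples of Brock-Dunfield \cite{BD} and Guo \cite{Guo}.

Two of our ingredients are well known. Renormalized volume is a K\"ahler potential for the Weil-Petersson metric \cite{TT,KS}, and Theorem \ref{martingale} is a short consequence. The principle that growth in homology is measured by the degree of the Hodge bundle is due to Kontsevich and Forni \cite{Kon,For}, and Daniel and Deroin \cite{DD} developed it for Brownian motion on compact K\"ahler manifolds. The factor $6\pi$ between the two potentials also appears in the isomorphism of Guillarmou and Moroianu \cite{GM} between the Chern-Simons and determinant line bundles, which rests on a formula of Zograf. Our contribution is to turn these relations into asymptotic formulas for closed manifolds.

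\medskip
\noindent{\bf The limiting manifold.} The quasifuchsian manifolds $Q(X_t,Y)$ converge, and their limit accounts for all bounded harmonic functions. We deduce this from the theorem of Kaimanovich and Masur \cite{KM} on random walks.

\begin{theorem}\label{boundary}
For each $Y$, almost surely $Q(X_t,Y)$ converges algebraically to a singly degenerate manifold with uniquely ergodic ending lamination $\xi$. Every bounded Weil-Petersson harmonic function on $\Teich(S)$ has the form $X\mapsto\E_X\Psi(\xi)$ for a bounded Borel function $\Psi$.
\end{theorem}

Our results do not prove the Bergeron-Venkatesh conjecture, and we do not show that the manifolds $M(f_t)$ converge locally to $\mathbb H^3$ in large genus. The method also does not compute the rates for a finitely supported random walk.

\paragraph{Outline.}
In Section 2 we compute the growth of renormalized volume and of the Hodge norm along a Brownian path (Proposition \ref{rates}). In Section 3 we show that the mapping class $f_t$ contains, near each end, a random factor whose distribution we may prescribe (Lemma \ref{resample}). This gives the formula for torsion. In Section 4 we take these factors to contain large Dehn twists, so that $M(f_t)$ becomes a long Dehn filling of a manifold of known volume. As in \cite{Via}, the aim is to compare a closed manifold to a quasifuchsian one, but here no model manifold or moment condition is needed. Section 5 proves Theorem \ref{boundary}.

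\section{Brownian motion and K\"ahler potentials}

Let $n=3g-3$. The Weil-Petersson norm of a harmonic Beltrami differential is given by $\|\mu\|^2=\int_X|\mu|^2\rho_X^2$, where $\rho_X$ is the metric of curvature $-1$. Its K\"ahler form $\omega$ is $\frac12\sum d\ell\wedge d\tau$ in Fenchel-Nielsen coordinates \cite{W3}. For a real function $F$ on a K\"ahler manifold of dimension $m$ with K\"ahler form $\Omega$ we have
\begin{equation}\label{trace}
\Delta F\;\Omega^m=2m\,\ddb F\wedge\Omega^{m-1},\qquad
|\nabla F|^2\,\Omega^m=2m\,i\partial F\wedge\bar\partial F\wedge\Omega^{m-1}.
\end{equation}

\subsection{Renormalized volume}

We normalize $V_R$ as in \cite{BBB}. The function $V_R(X,Y)$ is smooth and symmetric, vanishes when $X=Y$, and is invariant under the diagonal action of $\Mod(S)$.

\begin{theorem}\label{facts}
Fix $Y$ and let $F=V_R(\cdot,Y)$.
\begin{enumerate}
\item {\rm(\cite{KS}, \cite[Section 3]{BBB})} We have $dF(\mu)=\Re\int_X\mu\phi$, where $\phi$ is the Schwarzian derivative of the projective structure of $Q(X,Y)$ on $X$. By the Nehari bound $\|\phi\|_\infty\le3/2$, it follows that $|\nabla F|^2\le9\pi(g-1)$.
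\item {\rm(\cite{TT,KS})} $\ddb F=\omega/2$.
\item {\rm(\cite{Sch}, \cite[Sections 2.6 and 3.2]{BBB})} $0\le V_C-V_R\le12\pi(g-1)$.
\end{enumerate}
\end{theorem}

Conventions for the constant in (2) vary, so we check it. The form $\ddb F$ does not depend on $Y$ \cite{Mc}, and we may evaluate it at $X=Y$. If $X$ leaves $Y$ with harmonic tangent vector $\mu$, the Ahlfors-Weill formula gives $\phi=\frac s2\bar\mu\rho_X^2+O(s^2)$ at time $s$. By (1), $F=\frac14s^2\|\mu\|^2+O(s^3)$, and this gives $\ddb F=\omega/2$.

Fix a base point $o\in\Teich(S)$ and write $V(f)=V_R(o,fo)$. Part (1) implies that
\begin{equation}\label{lipschitz}
|V(afb)-V(f)|\le C\big(d_{\rm WP}(o,ao)+d_{\rm WP}(o,bo)\big).
\end{equation}
Here and below, constants may depend on $g$.

\subsection{The Hodge norm}

Let $L\subset H_1(S;\Z)$ be a Lagrangian direct summand, such as the kernel of the map to the homology of a handlebody. We identify $L$ with a generator of $\Lambda^gL$, defined up to sign. Let $\|L\|_X$ be its Hodge norm on $X$ and put $U_L(X)=\log\|L\|_X$.

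Choose a symplectic basis whose $a$-cycles span $L$, and let $\Pi$ be the period matrix. The Gram matrix of the $a$-cycles is $(\Im\Pi)^{-1}$, so $U_L=-\frac12\log\det\Im\Pi$. The wedge of the normalized abelian differentials is a holomorphic frame of the Hodge line bundle, with squared norm a constant multiple of $\det\Im\Pi$. Thus the Chern form $\theta$ of the Hodge metric satisfies
\begin{equation}\label{hodge}
\ddb U_L=\pi\theta.
\end{equation}

For a variation $\dot\Pi$, put $A=(\Im\Pi)^{-1/2}\dot\Pi(\Im\Pi)^{-1/2}$. In this direction $|\partial U_L|^2=|\tr A|^2/16$, and the Levi form of $U_L$ is $\tr(A\bar A)/8$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{selfbound}
i\partial U_L\wedge\bar\partial U_L\le\tfrac g2\,\ddb U_L.
\end{equation}

\subsection{The boundary of moduli space}

The compactification $\Mbar_g$ is covered by finitely many orbifold charts in which $\cM_g$ is a product of disks and punctured disks. Patching the Poincar\'e metrics of these products gives a complete Hermitian metric $\omega_P$ on $\cM_g$ of finite volume. By completeness there are compactly supported functions $0\le\chi_k\le1$, eventually equal to $1$ on each compact set, with $|d\chi_k|\le1/k$ in this metric.

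The Teichm\"uller metric is the Kobayashi metric, so it is bounded by a multiple of the metric $\omega_P$. It dominates a multiple of the Weil-Petersson metric by Cauchy-Schwarz, and a multiple of $\theta$ by the Schwarz lemma for the period map. Hence
\begin{equation}\label{poincare}
\omega\le C\omega_P,\qquad 0\le\theta\le C\omega_P.
\end{equation}

{\bf Proof of Theorem \ref{martingale}:}
Pass to a finite manifold cover of $\cM_g$. By (\ref{trace}) and (\ref{poincare}), the Weil-Petersson energy $\int|\nabla\chi_k|^2\omega^n$ is $O(k^{-2})$. So compact sets have capacity zero. This implies that Brownian motion is recurrent and has infinite lifetime, whether or not the metric is complete \cite[Sections 5 and 6]{Gri}. Its lift to $\Teich(S)$ then has infinite lifetime too.

Let $F=V_R(\cdot,X_0)$. By Theorem \ref{facts} and (\ref{trace}) we have $\Delta F=n$. It\^o's formula shows that $F(X_t)-nt$ is a local martingale with quadratic variation $2\int_0^t|\nabla F|^2ds\le18\pi(g-1)t$. It is therefore a martingale, and is $o(t)$ almost surely. Part (3) of Theorem \ref{facts} gives the statement about $V_C$. \eproof

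Let $\kappa,\lambda,\delta$ be the usual classes on $\Mbar_g$. Wolpert showed that $\omega/\pi^2$ extends to a closed positive current in the class $\kappa$ with continuous local potentials (see \cite{W1,W2}, and \cite{Mir1} for the normalization).

\begin{lemma}\label{integral}
We have
$$\frac{\int_{\cM_g}\theta\wedge\omega^{n-1}}{\int_{\cM_g}\omega^n}=\frac{1+e_g}{12\pi^2}.$$
\end{lemma}

{\bf Proof:}
Let $\theta_0$ be the Chern form of a smooth metric on the Hodge line bundle over $\Mbar_g$. Since the potentials of $\omega$ are continuous, its powers are closed currents with no mass on the boundary, and they represent the powers of $\pi^2\kappa$ \cite{BT}. Hence
$$\int_{\cM_g}\omega^n=\pi^{2n}\kappa^n,\qquad\int_{\cM_g}\theta_0\wedge\omega^{n-1}=\pi^{2n-2}\lambda\kappa^{n-1}.$$

Comparing the two metrics gives a function $\psi$ on $\cM_g$ with $\pi(\theta-\theta_0)=\ddb\psi$. In a boundary chart, choose $L$ to contain the vanishing cycles. The normalized differentials then extend to a frame of the Hodge bundle, so $\psi-U_L$ is smooth across the boundary. By (\ref{hodge}), (\ref{selfbound}) and (\ref{poincare}), both $d\psi$ and $\ddb\psi$ are bounded with respect to $\omega_P$. Stokes' theorem gives $\int\chi_k\,\ddb\psi\wedge\omega^{n-1}=O(1/k)$, so we may replace $\theta_0$ by $\theta$ above.

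By Mumford's relation $12\lambda=\kappa+\delta$ \cite{Mum}, it remains to see that $\delta\kappa^{n-1}/\kappa^n=e_g$. The class $\delta$ is half the sum of the push-forwards of $\Mbar_{g-1,2}$ and of $\Mbar_{i,1}\times\Mbar_{g-i,1}$ for $1\le i\le g-1$. Under these gluing maps $\kappa$ pulls back to the sum of the classes $\kappa$ of the factors. Since $V_{g,k}=\int_{\Mbar_{g,k}}\exp(2\pi^2\kappa)$ \cite{Mir1}, we obtain
$$\frac{(2\pi^2)^{n-1}}{(n-1)!}\,\delta\kappa^{n-1}=\frac12\Big(V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}\Big),\qquad
\frac{(2\pi^2)^n}{n!}\,\kappa^n=V_{g,0}.$$
Dividing proves the lemma. \eproof

\subsection{The two rates}

We treat Theorems \ref{main} and \ref{compact} together. Let $G=\Mod(S)$ for $g\ge3$. For $g=2$, let $G$ be the quotient by the hyperelliptic involution. That involution is central and preserves every simple closed curve, so it changes neither $M(f)$ nor the hyperbolicity and volume of $T(f)$.

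Let $\cZ$ be either $\Teich(S)$ or the cover of $B$ corresponding to the kernel of the monodromy. In both cases $\cZ$ is a connected K\"ahler manifold with an equivariant holomorphic map to $\Teich(S)$. The group $G$ acts properly by isometries, freely off a null set, and with a quotient of finite volume.

Let $\cF\subset\cZ$ be a Borel fundamental domain and let $z_t$ be Brownian motion with $z_0$ uniform in $\cF$. Write $X_t$ for its image in $\Teich(S)$, and define $f_t\in G$ by $z_t\in f_t\cF$. The heat kernel is smooth, positive and symmetric, and has total mass one. So the process $y_t=f_t^{-1}z_t$ is stationary and ergodic.

Pull $V_R(\cdot,o)$ and $U_L$ back to $\cZ$. Their Laplacians are nonnegative $G$-invariant functions, and we let $v$ and $h$ be their respective averages over $\cF$. In the Weil-Petersson case, (\ref{trace}), (\ref{hodge}) and Lemma \ref{integral} give
\begin{equation}\label{wprates}
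v=n,\qquad h=2n\pi\cdot\frac{1+e_g}{12\pi^2}=\frac{n(1+e_g)}{6\pi}.
\end{equation}
On a compact base $(B,\Omega)$ of dimension $m$ we have $12\lambda=\kappa$, and so
\begin{equation}\label{brates}
v=m\pi^2\,\frac{\kappa\,[\Omega]^{m-1}}{[\Omega]^m},\qquad
h=2m\pi\,\frac{\lambda\,[\Omega]^{m-1}}{[\Omega]^m}=\frac v{6\pi}.
\end{equation}
Here $v>0$ because the map to $\Teich(S)$ is not constant. From now on $\|\cdot\|$ denotes the Hodge norm at $o$.

\begin{prop}\label{rates}
In probability, $V(f_t)/t\to v$ and $\log\|f_t^{-1}L\|/t\to h$.
\end{prop}

{\bf Proof:}
Let $F$ be either potential. By Theorem \ref{facts} or (\ref{selfbound}) we have $i\partial F\wedge\bar\partial F\le C\,\ddb F$. This inequality is preserved by holomorphic pull-back, so $|\nabla F|^2\le C\Delta F$ on $\cZ$. By the ergodic theorem, $\frac1t\int_0^t\Delta F(z_s)\,ds$ converges almost surely to $v$ or $h$. The local martingale in It\^o's formula has quadratic variation $O(t)$, and so is $o(t)$. Thus $F(z_t)/t$ has the same limit.

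The distribution of $f_t^{-1}X_t$ does not depend on $t$. Replacing $X_t$ by $f_to$ therefore changes $F$ by an amount bounded in probability. Finally, $\|L\|_{fo}=\|f^{-1}L\|$. \eproof

\section{Torsion in homology}

\subsection{Resampling}

A family of random elements of $G$ is {\em tight} if, for each $\epsilon>0$, there is a finite set in which each of them lies with probability at least $1-\epsilon$. The next lemma is a form of Nummelin's splitting of a Markov chain \cite{Num}.

\begin{lemma}\label{resample}
Let $I$ be a finite set and $w\colon I\to G$ any map. After enlarging the probability space, there are events $E_t$ with $\Prob(E_t)\to1$ on which
$$f_t=a_t\,w(\iota_t)\,c_t\,w(\iota_t')\,b_t.$$
The families $a_t$ and $b_t$ are tight. Conditionally on $E_t$ and $(a_t,b_t,c_t)$, the labels $\iota_t$ and $\iota'_t$ are independent and uniform in $I$.
\end{lemma}

{\bf Proof:}
For integers $k\ge1$ put $s_k=f_{k-1}^{-1}f_k$. Let $p$ be the heat kernel of $\cZ$ at time one. Given the past, $(s_k,y_k)$ has density $p(y_{k-1},sy)$ on $G\times\cF$. Choose a compact set $K\subset\cF$ of positive volume, and $\beta>0$ such that $p(y,sy')\ge2\beta$ for $y,y'\in K$ and $s\in w(I)$.

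We label some of the steps, using independent randomness at each step. If $y_{k-1},y_k\in K$, then each $\iota$ with $w(\iota)=s_k$ is chosen as the label of step $k$ with probability $\beta/(|I|\,p(y_{k-1},s_ky_k))$. In all remaining cases the step is unlabeled. The density of a step with label $\iota$ is then
$$\frac{\beta}{|I|}\,1_K(y_{k-1})\,1_K(y_k),$$
which does not depend on $\iota$. Now condition on $y_0,\dots,y_{\lfloor t\rfloor}$, on the set of labeled steps, on the increments of the unlabeled steps, and on the last increment $f_{\lfloor t\rfloor}^{-1}f_t$. Under this conditioning the labels are independent and uniform.

Let $E_t$ be the event that at least two of the first $\lfloor t\rfloor$ steps are labeled, and let $\iota_t,\iota_t'$ be the first and last labels. The products of the other increments define $a_t,c_t,b_t$.

By ergodicity, labeled steps have positive frequency, so $\Prob(E_t)\to1$. By stationarity, the probability that a given block of $j$ steps has no label tends to zero with $j$, uniformly in its position. Thus $a_t$ and $b_t$ are, with high probability, products of boundedly many initial or final increments. These increments are distributed like $f_s$ for some $0\le s\le1$. That family is tight, because $z_s$ and $y_s$ lie in a fixed compact set with high probability and the action is proper. \eproof

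\subsection{Transversality}

We represent real Lagrangian subspaces of $H_1(S;\mathbb R)$ by decomposable $g$-vectors. Then $L\wedge L'$ is a number, which is nonzero exactly when $L$ and $L'$ are transverse.

\begin{lemma}\label{transverse}
For each $\epsilon>0$ there are a finite set $I_\epsilon$, a map $u\colon I_\epsilon\to G$ and $\eta>0$ with the following property. For all real Lagrangians $L,L'$, the inequality
$$|L\wedge u(\iota)L'|\ge\eta\,\|L\|\,\|L'\|$$
holds for all but a fraction $\epsilon$ of the $\iota\in I_\epsilon$.
\end{lemma}

{\bf Proof:}
Let $D_1,\dots,D_k$ be Dehn twists generating $\Mod(S)$. The action of $D_j^x$ on homology is affine in $x$, and so extends to an algebraic one-parameter subgroup of $\Sp(2g,\mathbb C)$. These subgroups generate an algebraic group containing $\Sp(2g,\Z)$, which must be all of $\Sp(2g,\mathbb C)$. After repeating the list of twists enough times, the map $u(x)=D_1^{x_1}\cdots D_k^{x_k}$ takes $\mathbb C^k$ onto this group \cite[Proposition 2.2]{Bor}.

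For each pair $L,L'$, the function $L\wedge u(x)L'$ is therefore a nonzero polynomial of degree at most $gk$. It vanishes on at most a fraction $gk/R$ of $\{1,\dots,R\}^k$. Let $I_\epsilon$ be this set, with $R\ge gk/\epsilon$. The finitely many nonzero values stay bounded away from zero on a neighborhood of $(L,L')$. The space of pairs of unit Lagrangians is compact, so a single $\eta$ works for all pairs. \eproof

Let $H^\pm$ be our two handlebodies, and let $L^\pm$ be the kernel of $H_1(S;\Z)\to H_1(H^\pm;\Z)$. We write $fH$ for the handlebody whose meridians are the images under $f$ of those of $H$. We take
$$M(f)=H^-\cup(S\times[0,1])\cup fH^+.$$

\begin{theorem}\label{torsion}
The group $H_1(M(f_t);\Z)$ is finite with probability tending to one, and $\log|H_1(M(f_t);\Z)|/t\to h$ in probability.
\end{theorem}

{\bf Proof:}
The first homology of $M(f)$ is $H_1(S;\Z)/(L^-+fL^+)$. Its order is $|L^-\wedge fL^+|$ when this number is nonzero. We always have
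$$|L^-\wedge fL^+|=|f^{-1}L^-\wedge L^+|\le C\|f^{-1}L^-\|.$$

For the lower bound, apply Lemma \ref{resample} to the map $u$ of Lemma \ref{transverse}. On $E_t$ we can write $f_t=kub$, where $b$ is tight and the label of $u$ is uniform given $(k,b)$. With conditional probability at least $1-\epsilon$,
$$|L^-\wedge f_tL^+|=|k^{-1}L^-\wedge ubL^+|\ge\eta\,\|k^{-1}L^-\|\,\|bL^+\|.$$
Now $k^{-1}=ubf_t^{-1}$, and $u$ and $b$ are tight. So there is $\eta'>0$, independent of $t$, such that
$$|L^-\wedge f_tL^+|\ge\eta'\|f_t^{-1}L^-\|$$
with probability at least $1-2\epsilon-o(1)$. The theorem follows from Proposition \ref{rates}. \eproof

\section{Volumes of closed manifolds}

Fix a pants decomposition $P$ of $S$ whose dual graph is 3-edge-connected. No one or two of its curves separate $S$, so their homology classes are pairwise linearly independent. They span a Lagrangian $L_P$.

We use Thurston's hyperbolization theorem in the following form \cite{Mor}. Let $(N,A)$ be a pared manifold for which $\partial N\setminus A$ is a nonempty union of pairs of pants. Then $N\setminus A$ has a hyperbolic structure of finite volume with totally geodesic boundary. If $(N,A)$ is the product of a pair of pants with an interval, this structure collapses to a single thrice-punctured sphere, of volume zero. Since thrice-punctured spheres are rigid, such pieces glue isometrically along their boundaries to give complete hyperbolic manifolds, and their volumes add.

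\subsection{Maximal cusps}

Suppose $P$ and $qP$ have no curve in common, as is the case when $L_P\wedge qL_P\ne0$. Then $S\times[0,1]$ is pared along annuli about $P\times\{0\}$ and $qP\times\{1\}$. Let $C(q)$ be the resulting manifold with geodesic boundary.

\begin{lemma}\label{cusp}
There is a constant $A_0$, independent of $q$, such that
$$|\vol(C(q))-V(q)|\le A_0.$$
\end{lemma}

{\bf Proof:}
We open the cusps as in \cite{BO}. Each cusp of the double of $C(q)$ carries a curve obtained by doubling an arc across the corresponding annulus. Fill every cusp along $j$ times this curve. For large $j$, Thurston's Dehn surgery theorem \cite{Th} gives a hyperbolic orbifold. As $j\to\infty$, its volume tends to $2\vol(C(q))$ and the length of its singular locus tends to zero.

By Mostow rigidity, the reflection of the double is realized by an isometry. Each half is then a hyperbolic structure on $S\times[0,1]$ whose boundary is geodesic except for bending, by the angle $\pi-\pi/j$, along $P$ and $qP$. It is the convex core of a quasifuchsian manifold $Q(Y_j,Y'_j)$, and $V_C(Y_j,Y'_j)\to\vol(C(q))$.

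The conformal boundary is obtained by grafting, and the moduli of the grafted annuli tend to infinity. So $\ell_{Y_j}(P)$ and $\ell_{Y'_j}(qP)$ tend to zero. Any $X$ is within distance $\sqrt{2\pi\ell_X(P)}$ of the point of the Weil-Petersson completion at which $P$ is pinched \cite{W3}. Hence $d_{\rm WP}(o,Y_j)$ and $d_{\rm WP}(qo,Y_j')$ are at most $\sqrt{2\pi\ell_o(P)}+1$ for large $j$. Parts (1) and (3) of Theorem \ref{facts} complete the proof. \eproof

\subsection{Handlebodies}

A homological condition also controls the handlebodies. It allows a curve of $P$ to be a proper power in the fundamental group, and in that case we first remove a solid torus. For $\alpha\in P$, let $A_\alpha\subset S$ be an annular neighborhood of $\alpha$.

\begin{lemma}\label{pared}
Let $H$ be a handlebody with boundary $S$ whose Lagrangian is transverse to $L_P$. Then there are disjoint solid tori $J_\alpha\subset H$ with $J_\alpha\cap\partial H=A_\alpha$ such that $H_0=\overline{H\setminus\bigcup J_\alpha}$ is pared along the annuli $A'_\alpha=\overline{\partial J_\alpha\setminus A_\alpha}$.
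\end{lemma}

{\bf Proof:}
By transversality, the curves of $P$ are pairwise linearly independent in $H_1(H;\Z)$. Disjoint solid tori with $J_\alpha\cap\partial H=A_\alpha$ exist, since we may take collars. The index $k_\alpha$ of $\langle\alpha\rangle$ in $\pi_1(J_\alpha)$ divides the nonzero homology class of $\alpha$. We may therefore choose the solid tori to maximize $\sum k_\alpha$.

The annuli $A'_\alpha$ are incompressible. So $H_0$ is irreducible and its fundamental group is free. The group is nonabelian, as $\partial H_0$ has genus $g$. If $H_0$ is not pared, the annulus theorem \cite{JS} gives an embedded incompressible annulus $E$ with boundary in $\bigcup A'_\alpha$ that is not parallel into $\bigcup A'_\alpha$.

By linear independence, both boundary curves of $E$ lie in the same $A'_\alpha$, where they bound an annulus $E'$. The torus $E\cup E'$, pushed into the interior of $H_0$, is compressible and carries an essential loop. So $E\cup E'$ bounds a solid torus $J'\subset H_0$. Since $E$ is not parallel to $E'$, the subgroup $\langle\alpha\rangle$ has index $k'>1$ in $\pi_1(J')$.

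The group $\pi_1(J_\alpha\cup J')=\langle x,y\mid x^{k_\alpha}=y^{k'}\rangle$ injects into the free group $\pi_1(H)$, and this forces $k_\alpha=1$. Then $J_\alpha\cup J'$ is a solid torus of index $k'$, contradicting maximality. \eproof

\subsection{Random Dehn filling}

\begin{theorem}{\rm(Futer-Kalfagianni-Purcell \cite[Theorem 1.1]{FKP}, Thurston \cite{Th})}\label{filling}
Let $W$ be a hyperbolic 3-manifold of finite volume with disjoint embedded horocusps. Suppose $M$ is obtained by filling the cusps along slopes of length at least $\ell>2\pi$. Then $M$ is hyperbolic and
$$\big(1-(2\pi/\ell)^2\big)^{3/2}\vol(W)\le\vol(M)\le\vol(W).$$
\end{theorem}

An {\em $R$-twist} is a random mapping class $\prod_{\alpha\in P}D_\alpha^{x_\alpha}$, where $D_\alpha$ is the Dehn twist about $\alpha$ and the $x_\alpha$ are independent and uniform in $\{1,\dots,R\}$.

\begin{prop}\label{twist}
For each $0<\epsilon<1$ there is an $R=R(\epsilon,g)$ such that the following hold for independent $R$-twists $\tau,\tau'$. Let $q\in G$ satisfy $L_P\wedge qL_P\ne0$.
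\begin{enumerate}
\item With probability at least $1-\epsilon$, the manifold $T(\tau q)$ is hyperbolic and
$$(1-\epsilon)(V(q)-A_0)\le\vol(T(\tau q))\le V(q)+A_0.$$
\item Let $p,r\in G$ satisfy $L^-\wedge pL_P\ne0$ and $L_P\wedge rL^+\ne0$. With probability at least $1-\epsilon$, the manifold $M=M(p\tau q\tau'r)$ is hyperbolic and
$$(1-\epsilon)(V(q)-A_0)\le\vol(M)\le V(q)+A_0+A(p,r),$$
where $A(p,r)$ is finite and does not depend on $q$.
\end{enumerate}
\end{prop}

{\bf Proof:}
We begin with (2). After a change of marking, $M$ is the union of $S\times[0,1]$ with $\tau^{-1}p^{-1}H^-$ and $q\tau'rH^+$. Apply Lemma \ref{pared} to $p^{-1}H^-$ and to $rH^+$, and remove the resulting $2n$ solid tori from $M$. The twists are supported in the annuli along which these solid tori are attached. So the complement $W$ does not depend on $\tau$ or $\tau'$.

The manifold $W$ is obtained by gluing two pared pieces to $C(q)$ along thrice-punctured spheres. It is therefore hyperbolic, with
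$$\vol(W)=\vol(C(q))+A(p,r),$$
where $A(p,r)\ge0$ is the total volume of the two pieces.

Now $M$ is a Dehn filling of $W$. The slope on each cusp depends on a single exponent, which acts by a power of the Dehn twist of $\partial J_\alpha$ along $\alpha$. Since $\alpha$ is essential in $J_\alpha$, it has nonzero intersection with the meridian. Distinct exponents thus give distinct slopes.

Use the horocusps given by the Margulis lemma. The shortest closed geodesic on each of their boundary tori has a universal length. So each has at most $C\ell^2$ slopes shorter than $\ell$, with $C$ universal, and the probability that some filling slope is shorter than $\ell$ is at most $2nC\ell^2/R$. Choose first $\ell$ and then $R$ large in terms of $\epsilon$ and $g$. Theorem \ref{filling} and Lemma \ref{cusp} give (2).

For (1), remove $P$ from the fiber along which $\tau$ is performed. The complement does not depend on $\tau$, and is obtained by gluing the two sides of $C(q)$ together. Distinct exponents again give distinct slopes, and the same argument applies. \eproof

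\begin{theorem}\label{volume}
With probability tending to one, $M(f_t)$ and $T(f_t)$ are hyperbolic. Their volumes divided by $t$ converge to $v$ in probability.
\end{theorem}

{\bf Proof:}
Fix $\epsilon$, and take $I_\epsilon$ from Lemma \ref{transverse} and $R$ from Proposition \ref{twist}. Apply Lemma \ref{resample} to words $u\tau u'$, indexed by $I_\epsilon\times\{1,\dots,R\}^n\times I_\epsilon$. On $E_t$ we obtain
$$f_t=a\,u_1\tau u_2\,c\,u_3\tau'u_4\,b=p\tau q\tau'r,\qquad p=au_1,\quad q=u_2cu_3,\quad r=u_4b.$$
Given $a,b,c$, the six inserted factors are independent. Apply Lemma \ref{transverse} to each of $u_1,u_2,u_4$, holding the other factors fixed. The three transversality hypotheses of Proposition \ref{twist}(2) then hold with probability at least $1-3\epsilon$. They do not involve $\tau$ or $\tau'$. So the conclusion of that proposition holds with probability at least $1-4\epsilon-o(1)$.

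For fixed $\epsilon$, the elements $p,r,\tau,\tau'$ are tight as $t\to\infty$. Hence $A(p,r)$ is bounded in probability, and by (\ref{lipschitz}) so is $V(q)-V(f_t)$. Proposition \ref{rates} now shows that
$$(1-2\epsilon)v\le\vol(M(f_t))/t\le(1+\epsilon)v$$
with probability at least $1-4\epsilon-o(1)$. As $\epsilon$ is arbitrary, this proves the theorem for $M(f_t)$.

For the mapping torus, note that $f_t$ is conjugate to $\tau\hat q$, where
$$\hat q=u_2(cu_3\tau'rp)=(p\tau)^{-1}f_tp.$$
The first expression shows that $\hat q$ is independent of $\tau$, and that $L_P\wedge\hat qL_P\ne0$ with probability at least $1-\epsilon$. The second shows that $V(\hat q)-V(f_t)$ is bounded in probability. We conclude by Proposition \ref{twist}(1). \eproof

{\bf Proof of Theorem \ref{main} and Corollary \ref{ratio}:}
The limits follow from Theorems \ref{torsion} and \ref{volume} and formula (\ref{wprates}). Mirzakhani \cite{Mir2} proved that
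$$V_{g-1,2}/V_{g,0}=1+O(1/g),\qquad\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}=O(V_{g,0}/g),$$
and so $e_g=\pi^2/(3g)+O(g^{-2})$. In genus two we use $V_{1,1}=\pi^2/12$, $V_{1,2}=\pi^4/4$ and $V_{2,0}=43\pi^6/2160$. These give $e_2=185/43$ and $(1+e_2)/(6\pi)=38/(43\pi)$. \eproof

{\bf Proof of Theorem \ref{compact}:}
The limit follows from the same two theorems and formula (\ref{brates}). The construction of the families is standard. For $g\ge4$, let $\cM_g^\circ$ be the smooth variety of curves without automorphisms. It carries a universal family, and its fundamental group maps onto $\Mod(S)$. Its complement in the projective Satake compactification has codimension at least two. So a general curve cut out by hyperplanes is a smooth complete curve $B\subset\cM_g^\circ$. By the Lefschetz theorem for quasi-projective varieties \cite{GoM}, $B$ is connected and $\pi_1(B)\to\pi_1(\cM_g^\circ)$ is onto. \eproof

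\section{Convergence to the Bers boundary}

We return to the Weil-Petersson case, with $X_0$ uniform in $\cF$. Let $d_T$ be the Teichm\"uller distance.

\begin{lemma}\label{moment}
$\E\,d_T(X_0,X_1)<\infty$.
\end{lemma}

{\bf Proof:}
Let $\beta_X$ be the Bers embedding taking $X$ to $0$. Its image lies in the ball of radius $3/2$ of an $n$-dimensional normed space, and contains the open ball of radius $1/2$. So points with $\|\beta_X\|_\infty\le1/4$ are within Teichm\"uller distance $1$ of $X$. Choose a Hermitian norm $|\cdot|$ comparable to $\|\cdot\|_\infty$, with constants depending only on $n$. By the Schwarz lemma, $\ddb|\beta_X|^2\le C\omega_P$ uniformly in $X$. Hence $\Delta|\beta_X|^2\le C\zeta$, where $\zeta=\omega_P\wedge\omega^{n-1}/\omega^n$ is integrable on $\cM_g$ by (\ref{poincare}).

Put $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which $\|\beta_{X_{\sigma_j}}(X_s)\|_\infty=1/4$. It\^o's formula gives
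$$\Prob(\sigma_{j+1}\le1)\le C\,\E\int_{\min(\sigma_j,1)}^{\min(\sigma_{j+1},1)}\zeta(X_s)\,ds.$$
Summing over $j$ and using stationarity, we see that the number of $j\ge0$ with $\sigma_j\le1$ has finite mean. This number bounds $d_T(X_0,X_1)$. \eproof

{\bf Proof of Theorem \ref{boundary}:}
Label the steps as in Lemma \ref{resample}, with $I$ a point and $w$ the identity. Let $k_j$ be the $j$th labeled step and put $\gamma_j=f_{k_j}$. The point $y_{k_j}$ is uniform in $K$, independently of the preceding steps and of $\gamma_j$. So $\gamma_j$ is a random walk, and its step distribution $\nu$ has full support in $G$. By Lemma \ref{moment} and Kac's formula, $\nu$ has finite first moment for $d_T$. Orbits grow at most exponentially in $d_T$ \cite{ABEM}, so $\nu$ also has finite entropy.

Under these hypotheses, Kaimanovich and Masur \cite{KM} show that $\gamma_jo$ converges almost surely in Thurston's compactification to a filling uniquely ergodic lamination $\xi$, and that $\xi$ realizes the Poisson boundary of the walk. The points $X_{k_j}$ are at bounded distance from $\gamma_jo$, so they also converge to $\xi$.

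The Bers embedding of the slice $Q(\cdot,Y)$ is bounded and holomorphic, so it takes $X_t$ to a bounded martingale. Thus $Q(X_t,Y)$ converges almost surely. Since $X_{k_j}\to\xi$, the Bers inequality and the continuity of length \cite{Br2} show that $\xi$ is not realized in the limit. The limit is therefore singly degenerate, with ending lamination $\xi$.

Let $\Phi$ be bounded and harmonic, and let $\Phi_\infty=\lim\Phi(X_t)$. Write $\hat\Phi(f)$ for the average of $\Phi$ over $fK$. Then $\hat\Phi(\gamma_j)$ is the conditional expectation of $\Phi_\infty$ given all the steps up to $k_j$ with the final point $y_{k_j}$ omitted. It follows that $\hat\Phi$ is $\nu$-harmonic and that $\hat\Phi(\gamma_j)\to\Phi_\infty$. Hence $\Phi_\infty=\Psi(\xi)$ for a bounded Borel function $\Psi$. From any starting point the distribution of $X_1$ is equivalent to volume, so these almost sure statements hold from every $X$. Taking expectations gives $\Phi(X)=\E_X\Psi(\xi)$. \eproof

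\end{document}
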